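# Pointwise convergence of bilinear polynomial ergodic averages

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $\frac1N\sum_{n\le N}f(T^{P(n)}x)g(T^{Q(n)}x)$ converges almost everywhere for all integer polynomials $P,Q$ and all bounded $f,g$. This answers Bergelson's question for two functions and one transformation. In particular, Bourgain's double recurrence theorem holds along the squares.

## 1. Introduction

Let $T$ be an invertible measure-preserving transformation of a probability space $(X,\mu)$. For $P,Q\in\mathbb Z[n]$ put
$$A_N(f,g)(x)=\mathbb E_{n\le N}\,f(T^{P(n)}x)\,g(T^{Q(n)}x).$$
Bergelson [Be, Question 9] asked whether such averages converge almost everywhere. The question is part of the Furstenberg–Bergelson–Leibman conjecture. For general systems the known cases are:

- one of $P,Q,P-Q$ is constant (Bourgain [B1]);
- $P$ and $Q$ are linear (Bourgain [B2]);
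- $\deg P\ne\deg Q$ (Krause–Mirek–Tao [KMT] for $P(n)=n$, and Kosz–Mirek–Peluse–Wan–Wright [KMPWW] in general).

Fornal and Krause [FK] recently extended [B2] to the primes and to $\lfloor n^c\rfloor$, $1\le c<7/6$. They pose the case $(n^2,-n^2)$ as an open problem [FK, Problem 4]. The preprint [O] treats linear iterates in mixing systems.

**Theorem 1.** *For all $P,Q\in\mathbb Z[n]$ and $f,g\in L^\infty(X)$, the averages $A_N(f,g)$ converge almost everywhere. The same holds for $f\in L^{p_1}$ and $g\in L^{p_2}$ with $1/p_1+1/p_2<1$.*

The new cases are all pairs with $\deg P=\deg Q\ge2$ and $P-Q$ nonconstant. Examples are $(n^2,-n^2)$, $(n^3,2n^3+n)$ and $(n^2,n^2+n)$.

**Method.** The average along $(n^2,-n^2)$ is both a Radon transform and modulation invariant. Hsu and Lie [HL] handle this combination for the Carleson–Radon transform by separating the two features. Curvature is used at a single scale, where it gives a decay estimate and an $L^p$-improving estimate. Modulation invariance is treated across scales on enlarged tiles, losing only logarithms of the enlargement. The improving exponent then makes the final sum converge.

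We use this scheme with arithmetic in place of curvature. Section 3 proves the single-scale estimates, including an improving exponent $p>2$. Section 4 enlarges frequencies by major arcs and shows that the averages change by $\epsilon$ in local $L^p$ only about $\epsilon^{-2}$ times, up to logarithms. Since $p>2$, this gives convergence in Section 5. Equal leading coefficients need a separate argument, given in Section 6.

## 2. Reductions

The second assertion of Theorem 1 follows from the first by density, Hölder's inequality and the polynomial maximal inequality of [B1]. So assume $|f|,|g|\le1$. We may also assume $P(0)=Q(0)=0$. By the known cases, we may take $P\ne Q$, both of degree $d\ge1$. Write
$$P=\sum_{j=1}^dP_jn^j,\qquad Q=\sum_{j=1}^dQ_jn^j,\qquad \alpha=P_d,\quad\beta=Q_d .$$

It suffices to prove convergence along $N_k=\lfloor\theta2^k\rfloor$ for each fixed $\theta\in[1,2)$. Indeed, all these limits equal the $L^2$ limit, which exists by [Wa]. Moreover $|A_N-A_{N'}|\le2(1-N/N')$ for $N\le N'$, so we can let $\theta$ run over increasingly dense finite sets.

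Write $e(t)=e^{2\pi it}$, $e_\xi(x)=e(\xi x)$, and $\|\cdot\|_{\mathbb T}$ for distance to $\mathbb Z$. Constants may depend on $P,Q$. For small $\epsilon>0$ put $\ell=\log(1/\epsilon)$.

**In Sections 3–5 we assume $\alpha\ne\beta$.** We work on $\mathbb Z$, where $A_N(f,g)(x)=\mathbb E_{n\le N}f(x+P(n))g(x+Q(n))$. Thus
$$A_N(e_\xi,e_\eta)=m_N(\xi,\eta)e_{\xi+\eta},\qquad m_N(\xi,\eta)=\mathbb E_{n\le N}e(\xi P(n)+\eta Q(n)).$$

## 3. One scale

Let $L=N^d$. A *window* is an interval of length $O(L)$. Put
$$\|u\|_t=\Big(\frac1L\sum_x|u(x)|^t\Big)^{1/t},\qquad \|u\|_{\rm F}=\sup_\xi\frac1L\Big|\sum_xu(x)e(-\xi x)\Big|,$$
$$\Lambda(h,f,g)=\frac1L\sum_xh(x)A_N(f,g)(x),\qquad A^Ru(x)=\mathbb E_{n\le N}u(x+R(n)).$$

We use Weyl's inequality in the following form [GT, Proposition 4.3].

**(W)** If $0<\kappa<1/2$ and $|\mathbb E_{n\le N}e(\sum_{j\le d}\theta_jn^j)|\ge\kappa$, then some $1\le q\le\kappa^{-C}$ satisfies $\|q\theta_j\|_{\mathbb T}\le\kappa^{-C}N^{-j}$ for all $j\ge1$.

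Consequently, for $R\in\{\pm P,\pm Q,\pm(P-Q)\}$ and any real polynomial $\psi$ of degree at most $d$,
$$\big|\{\xi\in\mathbb T:|\mathbb E_{n\le N}e(\xi R(n)+\psi(n))|\ge\kappa\}\big|\lesssim\kappa^{-C}/L.\tag{1}$$

**Lemma 2.** *There are $p\in(2,3]$ and $\lambda>1$ such that, for these $R$ and all $t\ge2$,*
$$\|A^Ru\|_{\lambda t}\le C^{1/t}\|u\|_t,\qquad\|A^Ru\|_p\lesssim\|u\|_2,\qquad\|A_N(u,v)\|_{p/2}\lesssim\|u\|_2\|v\|_2 .$$

*Proof.* By (1), the multiplier of $A^R$ has $L^a(\mathbb T)$ norm $O(L^{-1/a})$ for a large fixed $a$. Define $r<2$ by $1/r-1/r'=1/a$. Hausdorff–Young gives $\|A^Ru\|_{r'}\lesssim\|u\|_r$. Put $\lambda=r'/r$ and $p=4/r$.

Applying this to $|u|^{t/r}$ and using Jensen's inequality gives the first bound. The second follows because $2<p\le2\lambda$. Finally,
$$\|A_N(u,v)\|_1\le\|u\|_r\,\|A^{Q-P}|v|\|_{r'}\lesssim\|u\|_r\|v\|_r .$$
Apply this to $|u|^{2/r},|v|^{2/r}$ and use Jensen again. ∎

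### An inverse theorem for bounded functions

Call a quantity *moderate* if it is at most $\exp(\ell^{O(1)})$, and *large* if its modulus is at least $\exp(-\ell^{O(1)})$. An error is *negligible* if it can be made smaller than any prescribed large quantity. A nilsequence $F(\pi(y)\Gamma)$ on $G/\Gamma$ is *moderate* if it has degree $O(1)$, dimension $\ell^{O(1)}$, and moderate complexity and Lipschitz norm. Our terminology is that of [Le].

We quote four tools. They apply once $N$ exceeds a suitable moderate quantity.

**(T1)** ([Pe, Theorem 6.1], [KKL, Theorem 1.6].) If $h,f,g$ are 1-bounded and supported in a window, and $|\Lambda(h,f,g)|\ge\epsilon$, then each has normalized Gowers $U^s$ norm $\gtrsim\epsilon^{O(1)}$, for some $s=O(1)$. (The references give a box norm along progressions of length $\gtrsim L$. One application of Cauchy–Schwarz converts it to a Gowers norm.)

**(T2)** ([LSS, Theorem 1.2].) A 1-bounded function with large $U^s$ norm has large correlation with a moderate nilsequence.

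**(T3)** (Main theorem of [Le].) Suppose a moderate nilsequence in $O(1)$ variables has large mean on a box with sides at least $N$. Suppose $G$ has step $s$ and $F$ has a nonzero moderate vertical frequency $\xi$ on $G_{(s)}$. Then there are at most $\dim G$ horizontal characters $\eta$ of moderate size such that each $\eta\circ\pi$ has moderate $C^\infty$ norm on the box, and $\xi([w_1,\dots,w_s])=0$ for all $w_i$ in their common kernel.

**(T4)** ([Le, Appendices A and B].) Up to negligible uniform error, $F$ is a sum of moderately many moderate vertical characters. Given horizontal characters as in (T3), there is a factorization $\pi=\varepsilon\pi'\gamma$ in which $\varepsilon$ is smooth, $\gamma$ is rational and periodic modulo $\Gamma$, and $\pi'$ lies in their common kernel, all with moderate bounds. Moderate bounds persist under boundedly many products, moderate translations, and passages to moderately rational subgroups and quotients.

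**Proposition 3.** *If $h,f,g$ are 1-bounded and supported in a window, $|\Lambda(h,f,g)|\ge\epsilon$ and $N\ge\exp(\ell^C)$, then $\|h\|_{\rm F},\|f\|_{\rm F},\|g\|_{\rm F}\ge\exp(-\ell^C)$.*

*Proof.* Substituting $x-P(n)$ or $x-Q(n)$ for $x$ permutes the roles of the functions and preserves our assumptions on the polynomials. So it suffices to treat $h$. After translation, $h$ is supported in $[1,CL]$.

We begin with Manners's "stashing" argument, as in [AS]. Write $\Lambda(h,f,g)=L^{-1}\sum fu$, where
$$u(y)=\mathbb E_nh(y-P(n))g(y-P(n)+Q(n)).$$
By Cauchy–Schwarz, $\Lambda(h,\bar u,g)=\|u\|_2^2$ is large. By (T1) and (T2), $u$ correlates with a moderate nilsequence. That is, $\Lambda(h,\phi_1,g)$ is large for some moderate $\phi_1$. Repeating this in the last argument makes $\Lambda(h,\phi_1,\phi_2)$ large.

We now lower the step $s$ of $\phi_1,\phi_2$. Taking a product of nilmanifolds and using (T4), assume $\phi_i=F_i(\pi(\cdot)\Gamma)$, where $F_i$ has vertical frequency $\xi_i$. By Cauchy–Schwarz,
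$$\mathbb E_{x\le CL}\mathbb E_{n,n'\le N}\ \phi_1(x+P(n))\phi_2(x+Q(n))\overline{\phi_1(x+P(n'))\phi_2(x+Q(n'))}\tag{2}$$
is large. This is the mean of a nilsequence on $G^4$, with filtration $(G_{\lceil i/d\rceil}^4)_i$.

Suppose $s\ge2$ and $(\xi_1,\xi_2)\ne0$. Apply (T3). Let $(\eta_1,\dots,\eta_4)$ be one of the resulting characters, and write $p_i(y)=\eta_i(\pi(y))=\sum_jc_{ij}y^j$. Then
$$p_1(x+P(n))+p_2(x+Q(n))+p_3(x+P(n'))+p_4(x+Q(n'))\tag{3}$$
has moderate $C^\infty$ norm. Call $c$ *$j$-major* if $L^j\|qc\|_{\mathbb T}$ is moderate for some moderate integer $q\ge1$. Give $x$ weight $d$ and give $n,n'$ weight 1. For $j\ge1$, every monomial of weight $dj$ in (3) has a $j$-major coefficient.

We claim that $c_{ij}$ is $j$-major for $j\ge2$. Use descending induction on $j$. The coefficients of $x^{j-1}n^d$ and $x^{j-2}n^{2d}$ are
$$j(\alpha c_{1j}+\beta c_{2j})\qquad\text{and}\qquad\binom j2(\alpha^2c_{1j}+\beta^2c_{2j}),$$
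plus bounded integer combinations of the $c_{ij'}$ with $j'>j$. Since $\alpha\beta(\alpha-\beta)\ne0$, the claim follows for $i=1,2$. Using $n'$ gives it for $i=3,4$. The coefficients of $n^d$ and $x$ now show that $\alpha c_{11}+\beta c_{21}$ and $\sum_ic_{i1}$ are 1-major.

Thus moderate multiples of $\alpha\eta_1+\beta\eta_2$ and of $\sum_i\eta_i$, composed with $\pi$, have moderate $C^\infty[L]$ norm. Let $G'$ be the common kernel of all characters obtained in this way. For $w\in G'$, both $(w,w,w,w)$ and $(w^\alpha,w^\beta,1,1)$ lie in the common kernel given by (T3). Take a commutator of $j$ elements of the second kind and $s-j$ of the first. This gives
$$(\alpha^j\xi_1+\beta^j\xi_2)([w_1,\dots,w_s])=0\qquad(j=1,2;\ w_i\in G').$$
Hence $\xi_1$ and $\xi_2$ vanish on $G'_{(s)}$. If $\xi_1=\xi_2=0$, this holds with $G'=G$.

Factor $\pi=\varepsilon\pi'\gamma$ by (T4). Partition the relevant window into moderately many progressions on which $\gamma\Gamma$ is constant and $\varepsilon$ varies negligibly. On each of them, $\phi_i$ agrees up to negligible error with a moderate nilsequence on $G'/G'_{(s)}$, which has step less than $s$.

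After smoothing its endpoints, the indicator of a progression is a combination of linear phases of moderate total mass, up to negligible $\|\cdot\|_1$ error. By pigeonholing, $\Lambda(h,\phi_1',\phi_2')$ is large for some moderate nilsequences of step at most $s-1$.

After $O(1)$ repetitions we reach $s=1$, where we may take $\phi_i=e(p_i)$ with $p_i$ polynomial. Apply (T3) to (2) on $\mathbb R/\mathbb Z$. The same computation shows that the coefficient of $y^j$ in $p_i$ is $j$-major for $j\ge2$. Splitting into progressions once more makes some $\Lambda(h,e_\xi,e_\eta)$ large. Its modulus is at most $\|h\|_{\rm F}$. ∎

### From bounded functions to $L^2$

Direct truncation loses too much when the bounds are quasipolynomial. We first raise the integrability by power iteration.

**Proposition 4.** *There is $\delta=\exp(-\ell^{O(1)})$ with the following property. If $N\ge1/\delta$, the functions $f,g$ are supported in a window, $\|f\|_2,\|g\|_2\le1$ and $\min(\|f\|_{\rm F},\|g\|_{\rm F})\le\delta$, then $\|A_N(f,g)\|_1\le\epsilon$.*

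*Proof.* Say $\|f\|_{\rm F}\le\delta$, and suppose the conclusion fails. Choose a 1-bounded $h$, supported in a window, with $\Lambda(h,f,g)>\epsilon$. Put
$$Vu(y)=\mathbb E_nh(y-Q(n))\,u(y-Q(n)+P(n)).$$
Then $\Lambda(h,u,v)=L^{-1}\sum v\,Vu$, so $\|Vf\|_2>\epsilon$. The operator $V$ is an $L^2$ contraction, and its adjoint has the same form with $P,Q$ interchanged. Both have ranges supported in a fixed window.

For $\|u\|_2\le1$, Fourier inversion and (1) give
$$|\Lambda(h,u,e_\zeta)|\le\frac1L\int_{\mathbb T}|\hat u(\xi)\hat h(-\xi-\zeta)m_N(\xi,\zeta)|\,d\xi\lesssim\kappa+\kappa^{-C}\|u\|_{\rm F}.$$
Thus $\|Vu\|_{\rm F}\lesssim\|u\|_{\rm F}^c$ for some $0<c<1$, and likewise for $V^*$.

Let $m=\lceil C_1\log\ell\rceil$, $u=(V^*V)^mf$ and $q=2\lambda^{2m}$. Since $|Vv|\le A^{P-Q}|v|$, and similarly for $V^*$, iterating Lemma 2 gives $\|u\|_q\le B$ with $B\ge1$ independent of $m$. Also $\|u\|_{\rm F}\lesssim\delta^{c^{2m}}$. Jensen's inequality for the spectral measure of $V^*V$ gives $\|Vu\|_2\ge\epsilon^{2m+1}$.

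Let $u_0=u1_{|u|\le2B}$. Then $\|u-u_0\|_1+\|u-u_0\|_2^2\lesssim2^{-q}$. For large $C_1$ it follows that
$$\Lambda(h,u_0,\overline{Vu_0})=\|Vu_0\|_2^2\ge\epsilon^{4m+2}/4 .$$
All three functions are bounded by $2B$. If $1/\delta$ is large enough, Proposition 3 applies and yields
$$\exp(-(Cm\ell)^C)\le\|u_0\|_{\rm F}\lesssim\delta^{c^{2m}}+2^{-q}.$$
Choose $C_1$ so that $q$ is much larger than $(Cm\ell)^C$. Since $c^{-2m}=\ell^{O(1)}$, a choice $\delta=\exp(-\ell^{O(1)})$ gives a contradiction. ∎

## 4. All scales

Fix 1-bounded $f,g$ on $\mathbb Z$. In this section and the next, an *interval* is a set $J=[m2^{dk},(m+1)2^{dk})\cap\mathbb Z$ with $k=k(J)\ge0$. Write $\|\cdot\|_{t,J}$ and $\langle\cdot,\cdot\rangle_J$ for the normalized norms and inner product on $J$, and put
$$a_J=A_{N_{k(J)}}(f,g).$$
The *neighbours* of $J$ are the intervals of the same length within distance $C|J|$, including $J$. We choose $C$ so that $a_J|_J$ depends only on the values of $f,g$ on their union $J^*$.

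**Proposition 5.** *For every interval $I_0$ and small $\epsilon$, there is a family $\mathcal S\ni I_0$ of subintervals of $I_0$, with functions $b_S$ for $S\in\mathcal S$, such that*
$$\sum_{S\in\mathcal S}|S|\le\epsilon^{-2}\ell^{O(1)}|I_0|,\qquad\|a_J-b_{S(J)}\|_{p,J}\le\epsilon\ell^{O(1)}\quad\text{for all }J\subset I_0 .$$
*Here $S(J)$ is the smallest member of $\mathcal S$ containing $J$.*

As in [B2], we approximate $f,g$ locally by trigonometric polynomials. We select these by least squares with an $\ell^1$ penalty (the "lasso" of [Ti]). The penalty on a frequency drops when it comes into resonance with other frequencies, and this drop pays for the resulting change in $a_J$.

### Parameters and weights

Take $\delta$ from Proposition 4 applied with $\epsilon^3$. We may assume that $\delta\le\epsilon^3$ is a power of 2. With $C_2$ large, set
$$H=\delta^{-C_2},\qquad t_*=\lceil30\log H\rceil,\qquad D=\lceil3t_*\log_2H\rceil,\qquad\gamma=(dt_*\log H)^{-1}.$$
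Then $\log H$, $D$ and $1/\gamma$ are all $\ell^{O(1)}$. For $1\le j\le d$ and integers $t\ge1$ let
$$\mathcal B_{j,t}(k)=\{\vartheta\in\mathbb T:\|\vartheta-a/q\|_{\mathbb T}\le tH2^{-jk}\text{ for some }a\in\mathbb Z,\ 1\le q\le H^t\}.$$
These sets are symmetric, they grow as $k$ decreases, and $\mathcal B_{j,t}(k)+\mathcal B_{j,t'}(k)\subset\mathcal B_{j,t+t'}(k)$.

A *list* is a set $\Xi\subset\mathbb T$ with $|\Xi|\le H$. Define
$$n_{j,t}(\vartheta,k)=\max\big(1,\,|\Xi\cap(\vartheta+\mathcal B_{j,t}(k))|\big),$$
$$w^f_{\Xi,k}(\xi)=2-\gamma\sum_{j\le d}\sum_{t\le t_*}\log n_{j,t}(P_j\xi,k).$$
Define $w^g_{\Xi,k}$ in the same way with $-Q_j$ in place of $P_j$. The weights lie in $[1,2]$. They can only decrease when $\Xi$ grows or $k$ decreases.

### Penalized approximation

Fix a finite grid $\mathbb G\subset\mathbb T$ of spacing at most $\delta/|I_0|$. For $\sigma:\mathbb G\to\mathbb C$ let $F_\sigma=\sum_\xi\sigma(\xi)e_\xi$. Given $J$, $\Xi$ and $s\in\{\delta,2\delta,4\delta,\dots,4\}$, choose a minimizer $\sigma_s$ of
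$$\mathcal E_s(\sigma)=\|f-F_\sigma\|_{2,J}^2+s\sum_\xi w^f_{\Xi,k(J)}(\xi)|\sigma(\xi)|.$$
Comparison with $\sigma=0$, variation of one coefficient, and convexity give, respectively,
$$\|f-F_{\sigma_s}\|_{2,J}\le1,\qquad\sum_\xi|\sigma_s(\xi)|\le1/s;\tag{4}$$
$$|\langle f-F_{\sigma_s},e_\xi\rangle_J|\le s\ \text{ on }\mathbb G,\qquad|\langle f-F_{\sigma_s},e_\xi\rangle_J|\ge s/2\ \text{ on }\operatorname{supp}\sigma_s;\tag{5}$$
$$\mathcal E_s(\sigma)\ge\mathcal E_s(\sigma_s)+\|F_\sigma-F_{\sigma_s}\|_{2,J}^2\quad\text{for all }\sigma.\tag{6}$$
In particular $\sigma_4=0$. Since the grid is fine, the upper bound in (5) holds on all of $\mathbb T$ with $O(s)$ in place of $s$. By (4), (5) and the large sieve, a maximal $1/|J|$-separated subset of $\operatorname{supp}\sigma_\delta$ has $O(\delta^{-2})$ points. Call it a *net*.

Do the same for $g$, using $w^g$. Let $\Phi(J,\Xi)$ be the sum of all the minimum values, over $s$ and over both functions. Then $0\le\Phi\lesssim\log(1/\delta)$.

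Now let $S$ be an interval with a list $\Xi$. Let $\sigma_s$ denote the minimizers for $(S,\Xi)$, put $F=F_{\sigma_\delta}$, and let $G$ be the corresponding approximation to $g$. Enlarge $\Xi$ to $\Xi'$ by adding all $P_j\xi$ with $\xi$ in a net for $f$, and all $-Q_j\eta$ with $\eta$ in a net for $g$. In our construction $\Xi'$ will always be a list. For $k\le k(S)$ and $J\subsetneq S$ define
$$\Delta_S(k)=\sum_ss\sum_\xi\big(w^f_{\Xi,k(S)}-w^f_{\Xi',k}\big)(\xi)\,|\sigma_s(\xi)|+(\text{same for }g),$$
$$\mathcal D_S(J)=\sum_s\Big(\|f-F_{\sigma_s}\|_{2,J}^2+s\sum_\xi w^f_{\Xi,k(S)}(\xi)|\sigma_s(\xi)|\Big)+(\text{same for }g)-\Phi(J,\Xi').$$
All terms of $\Delta_S$ are nonnegative. Let $F_J,G_J$ be the approximations for $(J,\Xi')$ with $s=\delta$. By (6),
$$\mathcal D_S(J)\ge\Delta_S(k(J))+\|F-F_J\|_{2,J}^2+\|G-G_J\|_{2,J}^2 .\tag{7}$$
For any partition of $S$ into proper subintervals $J$ we have the identity
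$$\sum_J|J|\,\mathcal D_S(J)=|S|\,\Phi(S,\Xi)-\sum_J|J|\,\Phi(J,\Xi').\tag{8}$$

### A small drop in the penalty gives stability

**Lemma 6.** *There is $\epsilon_1=\epsilon\ell^{O(1)}\ge\epsilon$ with the following property. Suppose $D\le k_-<k(S)-D$ and $\Delta_S(k_-)\le\epsilon^2$. Then $F=F^0+F^1$ and $G=G^0+G^1$, where*
$$\|F^1\|_{2,S}^2+\|G^1\|_{2,S}^2\le\epsilon_1^2,\tag{9}$$
$$\sup_x|A_{N_k}(F^0,G^0)-A_{N_{k'}}(F^0,G^0)|\lesssim\delta^2\qquad(k_-<k,k'\le k(S)-D).\tag{10}$$

*Proof.* Put $k_1=k_-+1$ and $k_2=k(S)-1$. All counts $n_{j,t}$ in this proof use $\Xi'$. Let $Z$ be the set of $\xi\in\mathbb G$ such that
$$n_{j,t}(P_j\xi,k_1)>1.1\,n_{j,t}(P_j\xi,k_2)\quad\text{for some }j\le d,\ t\le t_* .$$
Let $Z_\rho$ be its $\rho$-neighbourhood, with $\rho$ uniformly random in $[0,H^{1/2}/|S|]$. Let $F^1$ be the part of $F$ with frequencies in $Z_\rho$. Define $G^1$ in the same way, using $-Q_j$.

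*Proof of (9).* If $\|\xi'-\xi\|_{\mathbb T}\le\rho$ and $1\le k\le k(S)$, then
$$P_j\xi+\mathcal B_{j,t}(k)\subset P_j\xi'+\mathcal B_{j,t}(k-1),$$
and the same holds with $\xi,\xi'$ interchanged. So each $\xi'\in Z_\rho$ satisfies $n_{j,t}(P_j\xi',k_-)>1.1\,n_{j,t}(P_j\xi',k(S))$ for some $j,t$. Its weight therefore drops by at least $\gamma\log1.1$. The hypothesis gives
$$s\sum_{\xi\in Z_\rho}|\sigma_s(\xi)|\lesssim\epsilon^2/\gamma\quad\text{for every }s.\tag{11}$$

Put $\nu_s=\sigma_s-\sigma_{2s}$ and $v_s=F_{\nu_s1_{Z_\rho}}$, so that $F^1=\sum_{s\le2}v_s$. Then
$$\|v_s\|_{2,S}^2=\langle F_{\nu_s},v_s\rangle_S-\langle F_{\nu_s}-v_s,v_s\rangle_S .$$
By (5), $|\langle F_{\nu_s},e_\xi\rangle_S|\le3s$ on $\mathbb G$. So the first term is $O(\epsilon^2/\gamma)$ by (11).

For the second term, $Z_\rho$ separates $\xi$ from $\xi'$ with probability at most $H^{-1/2}|S|\,\|\xi-\xi'\|_{\mathbb T}$. On the other hand, $|\langle e_\xi,e_{\xi'}\rangle_S|\le(|S|\,\|\xi-\xi'\|_{\mathbb T})^{-1}$. By (4), the second term has expected modulus $O(\delta^{-2}H^{-1/2})=O(\epsilon^2)$. Sum over the $\ell^{O(1)}$ values of $s$, treat $G^1$ likewise, and fix a suitable $\rho$. This proves (9).

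*Proof of (10).* Let $\xi,\eta$ be frequencies of $F^0,G^0$. By (4), it suffices to show that $m_{N_k}(\xi,\eta)$ varies by $O(\delta^4)$ over the stated range of $k$. We may assume its modulus is at least $\delta^4$ for one such $k$. By (W), there are $q\le H$ and integers $a_j$ with
$$\|P_j\xi+Q_j\eta-a_j/q\|_{\mathbb T}\le H2^{-jk_1}\qquad(1\le j\le d).\tag{12}$$

Fix $j$. Let $X_t$ and $Y_t$ be the intersections of $\Xi'$ with $P_j\xi+\mathcal B_{j,t}(k_1)$ and $P_j\xi+\mathcal B_{j,t}(k_2)$, respectively. Define $X_t',Y_t'$ in the same way, centred at $-Q_j\eta$. All these sets are nonempty by the construction of $\Xi'$. Since $\xi,\eta$ were not removed, and by (12), we have for $2\le t<t_*$
$$|X_t|\le1.1|Y_t|,\qquad|X_t'|\le1.1|Y_t'|,\qquad X_{t-1}\subset X_t'\subset X_{t+1}.$$

Because $1\le|X_t|\le H$, some such $t$ satisfies $|X_{t+1}|\le1.1|X_{t-1}|$. Then $Y_t$ and $Y_t'$ are subsets of $X_{t+1}$, each of size at least $|X_{t+1}|/1.21$. They must intersect, so
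$$P_j\xi+Q_j\eta\in\mathcal B_{j,2t_*}(k_2).$$
The fraction witnessing this has denominator at most $H^{2t_*}$. It lies within $3t_*H2^{-D}<H^{-2t_*-1}$ of $a_j/q$, so the two fractions coincide modulo 1. Thus (12) improves to
$$\|P_j\xi+Q_j\eta-a_j/q\|_{\mathbb T}\le2t_*H2^{-jk_2}.$$
For every $D\le k\le k(S)-D$ we conclude that
$$m_{N_k}(\xi,\eta)=\mathbb E_{n\le q}\,e\Big(\sum_ja_jn^j/q\Big)+O(1/H).$$
The main term does not depend on $k$. ∎

### Proof of Proposition 5

If $k(I_0)\le D$, take all subintervals, with $b_S=a_S$. Otherwise we construct generations of intervals called *tops*, starting from $I_0$ with the empty list.

Let $S$ be a top with $k(S)>D$. Let $k_-$ be the least $k\in[D,k(S))$ with $\Delta_S(k)\le\epsilon^2$, and put $k_-=k(S)$ if there is none. Apply Lemma 6 if $k_-<k(S)-D$. Otherwise put $F^1=G^1=0$. The *successors* of $S$ are the maximal $J\subsetneq S$ satisfying at least one of:

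1. $\mathcal D_S(J)>\epsilon^2$;
2. $\|F^1\|_{2,J}^2+\|G^1\|_{2,J}^2>2\epsilon_1^2$;
3. $k(J)=D$.

They partition $S$. Each becomes a top with list $\Xi'$. Tops with $k(S)=D$ have no successors.

**Total length of the tops.** Run $M=\lceil\epsilon^{-3}\rceil$ generations. The lists have size $O(M\delta^{-2})\le H$. Let $\Sigma$ be the total length of the tops so far.

By (7), $\mathcal D_S\ge0$. Telescoping (8) shows that tops of type 1 have total length at most $\epsilon^{-2}\Phi(I_0,\emptyset)|I_0|$. By (9), those of type 2 have total length at most $\Sigma/2$. Those of type 3 are disjoint. Hence
$$\Sigma\lesssim\epsilon^{-2}\log(1/\delta)|I_0|.$$
Generation $M$ has length at most $\Sigma/M\le|I_0|/2$. Restart on each of its intervals with the empty list, and repeat. Summing a geometric series, all tops together have length at most $\epsilon^{-2}\ell^{O(1)}|I_0|$.

**Regular and singular intervals.** For a top $S$ with $k(S)>D$, let $\mathcal C(S)$ consist of the $J\subsetneq S$ contained in no successor. By (7), they satisfy $k(J)\ge k_-$. Call $J\in\mathcal C(S)$ *regular* if $k_-<k(J)\le k(S)-D$ and all its neighbours belong to $\mathcal C(S)$. Call all other subintervals of $I_0$ *singular*.

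Apart from the tops, singular intervals are of three kinds:

- Those with $k(J)<D$. They have total length $D|I_0|$.
- Those in $\mathcal C(S)$ at an excluded scale. They have total length $O(D|S|)$ for each $S$.
- Those in $\mathcal C(S)$ with a neighbour outside $\mathcal C(S)$. Such a $J$ lies within $O(|J|)$ of an endpoint of a top $S'$ with $|S'|\ge|J|$. They have total length $O(|S'|)$ for each $S'$.

So the singular intervals have total length at most $\epsilon^{-2}\ell^{O(1)}|I_0|$.

**Approximation on regular intervals.** Let $J\in\mathcal C(S)$ be regular. On each neighbour $J'$ write
$$f=F^0+f'+f'',\qquad f'=F^1+F_{J'}-F,\qquad f''=f-F_{J'},$$
and decompose $g$ likewise. Restrict all functions to $J^*$ and use the norms of Section 3 with $N=N_{k(J)}\ge1/\delta$. Conditions 1 and 2 fail for every neighbour. So (4), (5) and (7) give
$$\|f'\|_2,\|g'\|_2\lesssim\epsilon_1,\qquad\|f''\|_2,\|g''\|_2\lesssim1,\qquad\|f''\|_{\rm F},\|g''\|_{\rm F}\lesssim\delta .$$
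On $J$ we have
$$a_J-A_N(F^0,G^0)=A_N(f'+f'',g)+A_N(f,g'+g'')-A_N(f'+f'',g'+g'').$$
By Proposition 4, every term containing $f''$ or $g''$ has $L^1$ norm $O(\epsilon^3)$. Since $f,g$ are bounded, Lemma 2 shows that $A_N(f',g)$ and $A_N(f,g')$ have $L^p$ norm $O(\epsilon_1)$. It also gives $\|A_N(f',g')\|_{p/2}\lesssim\epsilon_1^2$. Together with (10), this yields on $J$
$$a_J-A_{N_{k(S)-D}}(F^0,G^0)=u_1+u_2+u_3,$$
where $\|u_1\|_{p,J}\lesssim\epsilon_1$, $\|u_2\|_{p/2,J}\lesssim\epsilon_1^2$ and $\|u_3\|_{1,J}\lesssim\epsilon^3$.

Let $b^S$ be the pointwise projection of $A_{N_{k(S)-D}}(F^0,G^0)$ onto the closed unit disc. Since $|a_J|\le1$,
$$|a_J-b^S|^p\le\min(2,|u_1|+|u_2|+|u_3|)^p\lesssim|u_1|^p+|u_2|^{p/2}+|u_3|.$$
As $p\le3$, we obtain $\|a_J-b^S\|_{p,J}\lesssim\epsilon_1$.

Finally, let $\mathcal S$ consist of the singular intervals and their subintervals one scale down. For singular $I$ put $b_I=a_I$. For regular $I\in\mathcal S\cap\mathcal C(S)$ put $b_I=b^S$. If $S(J)$ is singular, then $J=S(J)$. Otherwise all intervals between $J$ and $S(J)$ are regular, so they belong to the same $\mathcal C(S)$. In both cases the required estimate holds. ∎

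## 5. Proof of Theorem 1 when $\alpha\ne\beta$

Apply Proposition 5 with $\epsilon=2^{-m}$ for each large $m$. Call the family $\mathcal S_m$, and write $b_{m,J}$ for the function assigned to $J$. For every interval $I\subset I_0$,
$$\|b_{m,I}-b_{m+1,I}\|_{p,I}\lesssim m^C2^{-m}.$$
Define
$$E_m=\bigcup_{I\in\mathcal S_m\cup\mathcal S_{m+1}}\{x\in I:|b_{m,I}(x)-b_{m+1,I}(x)|>2^{-cm}\}.$$
Since $p>2$, Chebyshev's inequality gives, for small $c>0$,
$$|E_m|\lesssim m^{O(1)}2^{2m-p(1-c)m}|I_0|\lesssim2^{-cm}|I_0|.$$

For any $J$, the pair $(b_{m,J},b_{m+1,J})$ equals $(b_{m,I},b_{m+1,I})$, where $I$ is the smallest member of $\mathcal S_m\cup\mathcal S_{m+1}$ containing $J$. Also $b_{m,J}\to a_J$ on the finite set $J$ as $m\to\infty$. Therefore, for $x\notin\bigcup_{m'\ge m}E_{m'}$,
$$|a_J(x)-b_{m,J}(x)|\lesssim2^{-cm}\quad\text{for all }J\text{ with }x\in J\subset I_0 .$$
Outside a further set of size $m^{O(1)}2^{-m}|I_0|$, the point $x$ lies in at most $2^{3m}$ members of $\mathcal S_m$.

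Thus, for all but a proportion $O(2^{-cm})$ of $x\in I_0$, the sequence $(A_{N_k}(f,g)(x))_{k\le k(I_0)}$ splits into at most $2^{3m}$ consecutive blocks of diameter at most $C2^{-cm}$.

Return to $X$. Apply this to the sequences $f(T^nx)$ and $g(T^nx)$, integrate in $x$, and let $k(I_0)\to\infty$. Outside a set of measure $O(2^{-cm})$, the sequence $A_{N_k}(f,g)(x)$ makes fewer than $2^{3m}$ successive jumps larger than $C2^{-cm}$. Its oscillation at infinity is then at most $C2^{-cm}$. Letting $m\to\infty$ proves convergence almost everywhere. ∎

## 6. Proof of Theorem 1 when $\alpha=\beta$

Now $R=Q-P$ has degree $d'$ with $1\le d'<d$. Replacing $T$ by $T^{-1}$ if necessary, assume $\alpha>0$. We follow the division into small and large scales used in [B1] and [KMT].

Regard $T$ as a unitary operator, and let $M_f$ be multiplication by $f$. Then $A_N(f,g)=\mathcal L_Ng$, where
$$\mathcal L_N=\mathbb E_{n\le N}T^{P(n)}M_fT^{R(n)}.$$
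We identify bounded functions on $\mathbb T$ with operators by the spectral theorem, so that $e(\xi)$ corresponds to $T$. Let $\mathfrak M_j(Z)$ be the set of points within $ZN^{-j}$ of a fraction with denominator at most $Z$.

We use the multilinear Weyl inequality of [KMPWW] for the pair $(R,-P)$, whose degrees are distinct. It states that, for some $0<c<1$,
$$\big\|\mathbb E_{n\le N}u(x_1+R(n),x_2)\,v(x_1,x_2-P(n))\big\|_{\ell^1(\mathbb Z^2)}\lesssim(Z^{-c}+N^{-c})\|u\|_{\ell^2}\|v\|_{\ell^2},$$
provided that $\hat u$ vanishes for $\xi_1\in\mathfrak M_{d'}(Z)$, or that $\hat v$ vanishes for $\xi_2\in\mathfrak M_d(Z)$. Insert smooth frequency cutoffs, apply Calderón transference, and use
$$\int h\,\mathcal L_Ng=\int f\,\mathbb E_n(T^{R(n)}g)(T^{-P(n)}h).$$
This gives the $L^2$ operator bounds
$$\|\mathcal L_N1_{\mathfrak M_{d'}(Z)^c}\|+\|1_{\mathfrak M_d(Z)^c}\mathcal L_N\|\lesssim Z^{-c}+N^{-c}.\tag{13}$$
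They hold in every $\sigma$-finite system, including the shift on $\mathbb Z$.

### The model

For $u,v\in\{1,2,4,\dots\}$ put $z=2\max(u,v)$. Let $\mathcal R_u$ be the set of fractions in $\mathbb T$ with reduced denominator in $(u/2,u]$. Fix a smooth $\chi$ with $1_{[-1/2,1/2]}\le\chi\le1_{[-1,1]}$, and put $\chi_r(\xi)=\chi(z^{20d}(\xi-r))$. Define
$$B=\sum_{s\in\mathcal R_u,\ r\in\mathcal R_v}\mathcal G(s,r)\,\chi_sM_f\chi_r,\qquad\mathcal G(s,r)=\lim_{N\to\infty}\mathbb E_{n\le N}e(sP(n)+rR(n)).$$
For $N=z^{10}$, the sum defining $\mathcal G$ is within $O(z^{-8})$ of its limit. For $n\le N$ we also have $\|\chi_sT^{P(n)}-e(sP(n))\chi_s\|\lesssim z^{-10d}$, and similarly for $R$. Hence $B=(\sum\chi_s)\mathcal L_N(\sum\chi_r)+O(z^{-4})$, and (13) gives
$$\|B\|\lesssim z^{-c}.\tag{14}$$

Let $\kappa_k$ be the law of $\lfloor\alpha N_k^dt^d\rfloor$ for $t$ uniform in $[0,1]$. Let $\upsilon_m$ be the uniform measure on $\{0,\dots,m-1\}$. Write $\hat\kappa(\xi)=\sum_m\kappa(m)e(m\xi)$. The masses of $\kappa_k$ are nonincreasing, so summation by parts gives the second of the bounds
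$$|\hat\kappa_k(\xi)-1|\lesssim N_k^d\|\xi\|_{\mathbb T},\qquad|\hat\kappa_k(\xi)|\lesssim(N_k^d\|\xi\|_{\mathbb T})^{-1/d}.\tag{15}$$
Let $K_k$ equal $\hat\kappa_k(\xi-s)$ on $\operatorname{supp}\chi_s$, for $s\in\mathcal R_u$. Let $K_k'$ equal $\hat\upsilon_{N_k^{d'}}(\xi-r)$ on $\operatorname{supp}\chi_r$, for $r\in\mathcal R_v$. Both vanish elsewhere. Set
$$b_k^{u,v}=K_kBK_k'g .$$
Finally, let $Z_k$ be a power of 2 comparable to $k^{C_3}$, with $C_3$ large.

**Lemma 7.** $\ \sum_k\big\|\mathcal L_{N_k}g-\sum_{u,v\le Z_k}b_k^{u,v}\big\|_2^2<\infty$.

*Proof.* Write $N=N_k$ and $Z=Z_k$, with $k$ large. Let $E^u$ be the indicator of $\mathcal R_u+[-ZN^{-d},ZN^{-d}]$, and let $C^v$ be the indicator of $\mathcal R_v+[-N^{-d'},N^{-d'}]$.

First replace $g$ by $\sum_{v\le Z}C^vg$. Frequencies outside $\mathfrak M_{d'}(Z)$ cost $O(Z^{-c})$. The other discarded frequencies lie in the sets $\mathfrak M_{d'}(y)\setminus\mathfrak M_{d'}(y/2)$, for $y=2,4,\dots,Z$, on which $\mathcal L_N$ has norm $O(y^{-c})$. Such a frequency has distance between $N^{-d'}$ and $yN^{-d'}$ from the fractions of denominator at most $y$. For a given frequency and $y$, this happens for $O(\log y)$ values of $k$. So this error has $\ell^2_kL^2$ norm $\lesssim\sum_yy^{-c}(\log y)^{1/2}<\infty$.

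Next insert $\sum_{u\le Z}E^u$ on the left, at cost $O(Z^{-c})$.

Write points of the arcs of $E^u$ and $C^v$ as $s+\zeta$ and $r+\eta$. The multipliers $e(\zeta P(n))$ and $e(\eta R(n))$ are $O(Z/N)$-Lipschitz in $n$. The scalar $e(sP(n)+rR(n))$ has period at most $Z^2$. Summing over periods gives
$$E^u\mathcal L_NC^v=\int_0^1U_tE^uBV_tC^v\,dt+O(Z^7/N),$$
where $U_t=e(\zeta\lfloor\alpha N^dt^d\rfloor)$ and $V_t=e(\eta R(Nt))$.

The multiplier $V_tC^v-K_k'$ is $O(\min(N^{d'}|\eta|,(N^{d'}|\eta|)^{-1}))$, which is uniformly square summable in $k$. By (14), replacing $V_tC^v$ by $K_k'$ costs $O(z^{-c})$ in $\ell^2_kL^2$. The integral then equals $E^uK_kBK_k'$. By (15), removing $E^u$ costs $O(z^{-c}Z^{-1/d})$. After summation over $u,v\le Z_k$, all these errors are square summable in $k$. ∎

**Lemma 8.** *For each $u,v$, the sequence $b_k=b_k^{u,v}$ converges almost everywhere, and $\|\sup_k|b_k|\|_1\lesssim z^{-c/2}$.*

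*Proof.* Put $W=z^{40d}z!$ and $k_0=\lceil10\log_2W\rceil=O(z^2)$.

*Small scales.* The multipliers $K_k$ and $K_k'$ have uniformly bounded total variation in $k$, by (15) and its analogue for $\upsilon$. Set $K_{-1}=K'_{-1}=0$. For $k\le k_0$, write each multiplier as a sum of increments $\Delta_I$ over dyadic blocks $I$ of indices, with at most one block of each length. For two fixed block lengths, the spectral theorem gives
$$\sum_{I,I'}\|(\Delta_IK)B(\Delta_{I'}K')g\|_2^2\lesssim\|B\|^2 .$$
Summing over the pairs of lengths gives the Rademacher–Menshov bound
$$\Big\|\sup_{k\le k_0}|b_k|\Big\|_2\lesssim z^{-c}\log^2z .$$

*Large scales.* Let $k>k_0$. Let $\kappa_k'$ be the law of $W\lfloor\alpha N_k^dt^d/W\rfloor$, and put
$$M_k=\lfloor N_k^{d'}/W\rfloor,\qquad g_k=\mathbb E_{0\le m<M_k}T^{Wm}g .$$
Define $\tilde B$ like $B$, replacing each cutoff $\chi_r$, on both sides, by $\tilde\chi_r=\chi_r\hat\upsilon_W(\cdot-r)$. Then $\|\tilde B\|\le\|B\|$. Monotonicity of the masses gives $\|\kappa_k-\kappa_k'*\upsilon_W\|_{\ell^1}\lesssim W/N_k$, and the uniform measure factors in the same way. All denominators divide $W$, so
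$$\|b_k-\hat\kappa_k'\tilde Bg_k\|_2\lesssim W/N_k .$$
These errors sum to $O(W^{-9})$.

By Birkhoff's theorem, $g_k$ converges boundedly almost everywhere. So does $h_k=\tilde Bg_k$, since the cutoffs have summable kernels. Call its limit $h$. The operator $\hat\kappa_k'$ is a convex combination of Birkhoff averages of $T^W$, with weights moving to infinity as $k\to\infty$. Applying Birkhoff's theorem to $h$ and to $\sup_{k\ge k'}|h_k-h|$, and letting $k'\to\infty$, shows that $\hat\kappa_k'h_k$ converges almost everywhere.

By the maximal ergodic theorem, it remains to find $q>1$ with
$$\Big\|\sup_{k>k_0}|\tilde Bg_k|\Big\|_q\lesssim z^{-c/2}.\tag{16}$$

Let $\tilde B_x$ be the operator $\tilde B$ on $\mathbb Z$ built from the sequence $f(T^nx)$. For a $W$-periodic sequence $\phi$, let $\|\phi\|$ be its mean-square norm. Then
$$\|\tilde B_x\phi\|_\infty\lesssim z^4\|\phi\|,\qquad\|\tilde B_x\phi\|_{2,[0,W)}\lesssim z^{-c}\|\phi\|.\tag{17}$$
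The first bound holds because $\tilde\chi_r\phi=\hat\phi(r)e_r$. For the second, apply (14) on $\mathbb Z$ to $\phi1_{[-5W,5W]}$. The truncation is harmless, since the kernels of the cutoffs have mass $O(W^{-10})$ outside $[-2W,2W]$.

Let $\phi_k(x)$ be the periodic extension of $(g_k(T^mx))_{0\le m<W}$. Since $|T^Wg_k-g_k|\le2/M_k$,
$$\tilde Bg_k(T^mx)=\tilde B_x\phi_k(x)(m)+O(z^4/M_k)\qquad(0\le m<W).$$
For $\varrho>2$, let $V(x)$ be the $\varrho$-variation of $k\mapsto\phi_k(x)$ in $\|\cdot\|$. The $\varrho$-variation of Birkhoff averages is bounded on $L^2$ [B1]. Minkowski's inequality therefore gives $\|V\|_2\lesssim_\varrho1$.

The set $\{\phi_k(x)\}_k$ lies in the unit ball and has a $\tau$-net of size at most $1+(V(x)/\tau)^\varrho$. Chain through these nets for $\tau=1,\frac12,\dots,z^{-5}$. At each level, bound the supremum of the increments by their square sum and use the second part of (17). Use the first part for the final remainder. This gives
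$$\Big\|\sup_k|\tilde B_x\phi_k(x)|\Big\|_{2,[0,W)}\lesssim z^{-c}\sum_\tau\tau\big(1+(V(x)/\tau)^\varrho\big)^{1/2}+z^{-1}\lesssim z^{-c/2}\big(1+V(x)^{\varrho/2}\big),$$
provided $\varrho$ is close enough to 2. Raise this to the power $q=4/\varrho\in(1,2)$ and integrate in $x$ to obtain (16). ∎

By Lemma 8, $\sum_{u,v}\sup_k|b_k^{u,v}|$ is finite almost everywhere. Hence $\sum_{u,v\le Z_k}b_k^{u,v}$ converges almost everywhere. By Lemma 7, so does $A_{N_k}(f,g)$. This completes the proof of Theorem 1. ∎
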